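\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\mi}{\mathfrak m}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{conj}{Conjectures (Hughes)}
\newtheorem*{ACHK}{Anderson--Cook--Hughes--Kumchev}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\title{The sharp exponent for maximal functions related to Waring's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maximal function of averages over the lattice points on the hypersurfaces $|x_1|^k+\dots+|x_d|^k=r^k$, where $k\ge3$. Hughes conjectured that it is bounded on $\ell^p(\Z^d)$ for $p>d/(d-k)$ and is of restricted weak type at the endpoint. We prove this, with weak type in place of restricted weak type, when $d>\min\{2k^3/(k+2),\,k^2+10^4k\}$. For large $k$ this condition agrees, up to $O(k)$, with the number of variables in which the asymptotic formula in Waring's problem is known. We also enlarge the range of $p$ in all remaining dimensions covered by earlier work.
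\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine the $\ell^p$ spaces on which the maximal function attached to Waring's problem is bounded, provided the dimension exceeds an explicit threshold of size $k^2+O(k)$. The new estimates concern the minor arcs. They replace the usual interpolation between $\ell^1$ and $\ell^2$.

\subsection{Arithmetic maximal functions}
Let $S_r$ be the set of $n\in\Z^d$ with $\sum_i|n_i|^k=r^k$, and let $N(r)=\#S_r$. For $f:\Z^d\to\mathbb C$ put
\[
A_rf(x)=\frac1{N(r)}\sum_{n\in S_r}f(x-n),\qquad A_*f=\sup_r|A_rf|,
\]
where $r>0$ runs over the radii with $N(r)\ne0$. Suppose that
\begin{equation}\label{count}
N(r)\eqsim r^{d-k}
\end{equation}
for these radii. If $f$ is the unit mass at the origin, then $A_*f(x)\eqsim|x|^{k-d}$ for $x\neq0$. So $A_*$ is unbounded on $\ell^p$ for $p\le d/(d-k)$.

\subsection{Previous results and conjectures}
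For $k=2$ and $d\ge5$ the theory is complete. After Magyar's work on dyadic blocks of radii \cite{Mag97}, Magyar, Stein and Wainger \cite{MSW} proved boundedness for $p>d/(d-2)$. At the endpoint, Ionescu \cite{Ion} obtained restricted weak type, and Lai and Liu \cite{LL} recently obtained weak type.

For $k\ge3$, Magyar \cite{Mag02} proved an $\ell^2$ bound in dimensions exponential in $k$. Hughes \cite{Hug} proved boundedness for $d>2k^2(k-1)$ and $p>d/(d-k^2(k-1))$; see \cite{Hug2} for refinements. Writing $\widetilde G_1(k)$ for the least dimension in which \eqref{count} holds, he proposed the following.

\begin{conj}
Let $d\ge\widetilde G_1(k)$. Then {\rm(1)} $A_*$ is bounded on $\ell^p(\Z^d)$ for $p>d/(d-k)$, and {\rm(2)} $A_*$ is of restricted weak type at $p=d/(d-k)$.
\end{conj}

The strongest earlier result that we know is in \cite{ACHK}. Set
\[
d_0=d_0(k)=k^2-\max_{2\le j\le k-1}\frac{kj-\min(2^j+2,\,j^2+j)}{k-j+1}.
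\]
Then $k^2-k\le d_0\le k^2$ and $d_0=k^2-k+O(\sqrt k)$. The condition $d>d_0$ is essentially the one under which the asymptotic formula in Waring's problem is known, and it implies \eqref{count}; see \cite[\S1]{ACHK}.

\begin{ACHK}
If $k\ge3$ and $d>d_0$, then $A_*$ is bounded on $\ell^p(\Z^d)$ whenever $p'<2+2\delta_0$. Here
\[
k\delta_0=\begin{cases}(d-d_0)/(k^2+k-d_0),& d\le k^2+k,\\ 1+(d-k^2-k)\max\{2^{1-k},(k^2-k)^{-1}\},& d>k^2+k.\end{cases}
\]
\end{ACHK}

The conjectured range is $p'<d/k$, which is always larger. For instance, when $d=2k^2$ the theorem gives $p'<2+O(1/k)$, and the conjecture asks for $p'<2k$. To our knowledge the conjectured exponent had not been reached for any $k\ge3$ in any dimension.

\subsection{Summary of results}
Define
\[
d_*(k)=\min\Big\{\frac{2k^3}{k+2},\ k^2+10^4k\Big\}.
\]

\begin{thm}\label{main}
Let $k\ge3$, $d>d_*(k)$ and $p=d/(d-k)$. Then for all $f\in\ell^p(\Z^d)$ and $\alpha>0$,
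\[
\#\{x\in\Z^d:A_*f(x)>\alpha\}\lesssim\alpha^{-p}\|f\|_p^p.
\]
Consequently $A_*$ is bounded on $\ell^q(\Z^d)$ if and only if $q>d/(d-k)$.
\end{thm}

Thus both conjectures hold for $d>d_*(k)$, the second in a stronger form. For $k=3,4,5$ this means $d\ge11,22,36$. We have not tried to optimize the constant $10^4$. In lower dimensions we have a partial result.

\begin{thm}\label{second}
Let $k\ge3$ and $d_0<d\le2k(k-1)$. Define $v_0$ by
\[
\frac1{v_0}=\frac12-\frac{(k^2-k-2)(d-d_0)}{d\,(2k^2-2k-d_0)}.
\]
Then $A_*$ is bounded on $\ell^p(\Z^d)$ whenever $p'<\min\{d/k,v_0\}$.
\end{thm}

\begin{rem}
One has $\delta_0\le(d-d_0)/(k(k^2+k-d_0))$, from which it follows that $2+2\delta_0<\min\{d/k,v_0\}$. So the two theorems improve on \cite{ACHK} for every $d>d_0$. For cubes in ten variables the range $p>20/11$ becomes $p>30/19$. We do not settle the conjectures for all $d\ge\widetilde G_1(k)$: apart from the cases of (1) contained in Theorem~\ref{second}, they remain open for $d\le d_*(k)$.
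\end{rem}

The circle method writes $A_r$ as an integral over $t$ of convolutions $T_t$ with phase $t\sum n_i^k$. We estimate $T_t$ from $\ell^p$ to $\ell^2$ by the $TT^*$ method, as in the Stein--Tomas theorem. The diagonal of $T_t^*T_t$ reproduces the example of the unit mass, and the other entries are Weyl sums of degree $k-1$. This suffices for $d>2k^3/(k+2)$, but the Cauchy--Schwarz step wastes half of the variables. To recover them we take moments of order comparable to $k$. These involve many values of $t$ at once, and we control them by a single application of Vinogradov's mean value theorem.

Several devices are borrowed. Gaining on the minor arcs by shifting the summation variable is due to Wooley \cite{Woo12}. Lemma~\ref{hua} adapts Bourgain's version of Hua's lemma \cite{Bou17}, and the divisor argument in Lemma~\ref{regular} is modelled on \cite{Bou93}. The major arcs are treated in the manner of \cite{Bou89,MSW}. Truncating $f$ at a height depending on the radius is also the first step in \cite{LL}.

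\subsection{Structure of the paper}
Section~\ref{s:not} fixes notation and Section~\ref{s:mach} collects estimates for exponential sums. In Section~\ref{s:circle} we decompose the operator and state one proposition for the major arcs and one for the minor arcs. The first is proved in Section~\ref{s:major} and the second in Sections~\ref{s:one} and~\ref{s:many}. Section~\ref{s:proof} deduces the theorems, and Section~\ref{s:erg} gives an application to ergodic averages.

\section{Notations}\label{s:not}

\begin{itemize}
\item $e(t)=e^{2\pi it}$, $\|t\|$ is the distance from $t$ to $\Z$, and $|\Omega|$ is the measure of $\Omega\subset\T$. The exponent conjugate to $p$ is $p'$.
\item $R\ge1$ is a power of $2$. Constants in $\lesssim$ may depend on $k$, $d$ and fixed Lebesgue exponents. We write $X\lessapprox Y$ if $X\lesssim_\epsilon R^\epsilon Y$ for every $\epsilon>0$. The letter $\delta$ denotes positive constants independent of $R$.
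\item Throughout, $k\ge3$, $\rho=d/k$, $s=k(k+1)$ and $s_0=k(k-1)$.
\item The major arcs $\Maj\subset\T$ are the union of the sets $|t-a/q|\le q^{-1}R^{1-k}$ with $1\le a\le q\le R$ and $(a,q)=1$. The minor arcs are $\mi=\T\setminus\Maj$.
\item On $\Z^d$ we write $\|f\|_{(p)}=(R^{-d}\sum|f|^p)^{1/p}$, and likewise on $\Z$ with $R^{-1}$. For $v\ge2$, $[T]_v$ is the least constant such that $\|Tf\|_{(2)}\le[T]_v\|f\|_{(v')}$.
\end{itemize}

Suppose that $T$ is sublinear and translation invariant, and that $Tf(x)$ depends only on the values of $f$ within $O(R)$ of $x$. By splitting $\Z^d$ into cubes, a bound from $\|\cdot\|_{(p_1)}$ to $\|\cdot\|_{(p_2)}$ with $p_1\le p_2$ need only be checked for $f$ supported in $[0,R)^d$. H\"older's inequality then gives
\begin{equation}\label{local}
[T]_u\lesssim[T]_v\quad(2\le u\le v),\qquad \|T\|_{\ell^{v'}\to\ell^{v'}}\lesssim[T]_v.
\end{equation}

\section{Some machinery from Waring's problem}\label{s:mach}

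\subsection{Vinogradov's mean value theorem}
For $\alpha\in\T^l$ let
\[
W_l(\alpha)=\max_I\Big|\frac1R\sum_{n\in I}e(\alpha_1n+\dots+\alpha_ln^l)\Big|,
\]
where $I$ runs over subintervals of $[-3R,3R]$. By partial summation, such a sum is still $O(W_l(\alpha))$ if we insert a weight with bounded supremum and bounded variation. Partition $\T^l$ into \emph{boxes} with sides $R^{-1},\dots,R^{-l}$.

\begin{lemma}\label{box}
Let $Z$ be a measure space, and let $\alpha:Z\to\T^l$ and $M:Z\to(0,\infty)$ be measurable. Suppose that for each $z$ the set of $z'$ for which $\alpha(z')$ and $\alpha(z)$ share a box has measure at most $M(z)$. Then
\[
\int_Z\frac{W_l(\alpha(z))^{l(l+1)}}{M(z)}\,dz\lessapprox1.
\]
\end{lemma}

\begin{proof}
The main conjecture in Vinogradov's mean value theorem \cite{BDG,Woo16} states that
\[
\int_{\T^l}\Big|\sum_{|n|\le3R}e(\alpha_1n+\dots+\alpha_ln^l)\Big|^{l(l+1)}d\alpha\lessapprox R^{l(l+1)/2}.
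\]
Completing the sums over $I$ costs a factor $O(\log2R)$, so $\int W_l^{l(l+1)}\lessapprox R^{-l(l+1)/2}$. By partial summation any two values of $W_l$ on one box are comparable. Hence $\sum_{\text{boxes}}\sup W_l^{l(l+1)}\lessapprox1$. Finally, the integral of $1/M$ over the preimage of a box is at most $1$.
\end{proof}

\subsection{A uniform version of Hua's lemma}
Write $\Delta_h(n)=(n+h)^k-n^k$.

\begin{lemma}\label{hua}
Let $2\le l<k$ with $k-l$ odd. Uniformly for integers $h\ne0$ and $|c_n|\le1$,
\[
\int_\T\Big|\frac1R\sum_{|n|\le R}c_ne(t\Delta_h(n))\Big|^{l(l+1)}dt\lessapprox R^{-l}.
\]
\end{lemma}

\begin{proof}
Put $n_0=l(l+1)$. We use decoupling for curves with torsion \cite{BDG}, \cite[Lemma 3.6]{GLYZ}, in the following special case. Let $\gamma:[0,1]\to\R^l$ satisfy $\|\gamma\|_{C^{l+1}}\lesssim1$ and $|\det(\gamma',\dots,\gamma^{(l)})|\gtrsim1$. Let $X$ be a power of $2$, and let $\psi$ be a Schwartz function with $\widehat\psi$ supported in the unit ball. Then
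\[
\Big\|\psi(X^{-l}z)\sum_{0\le n<X}e(z\cdot\gamma(n/X))\Big\|_{L^{n_0}(dz)}\lesssim_\epsilon X^{1/2+\epsilon}\|\psi(X^{-l}\cdot)\|_{L^{n_0}}.
\]
Take $\widehat\psi$ even and nonnegative, and expand the power. It follows that $\sum_{i\le n_0}(-1)^i\gamma(n_i/X)=0$ has $O(X^{n_0/2+\epsilon})$ solutions.

Now restrict $n$ to a range $X\le\pm n<2X$ with $X\le R$. Obtain $\varphi(\xi)$ from $\Delta_h(X\xi)$ by deleting the terms of degree less than $l$ and dividing by $X^l|h|(X+|h|)^{k-l-1}$. Since $k-l$ is odd,
\[
|(x+h)^{k-l}-x^{k-l}|\eqsim|h|(|x|+|h|)^{k-l-1}\qquad(x\in\R).
\]
So $|\varphi^{(l)}|\eqsim1$ for $1\le|\xi|\le2$, and the coefficients of $\varphi$ are $O(1)$. We may therefore apply the last paragraph to $(\xi,\dots,\xi^{l-1},\varphi(\xi))$ with $1\le\pm\xi\le2$. The system
\[
\sum_i(-1)^i\Delta_h(n_i)=0,\qquad\sum_i(-1)^in_i^j=b_j\quad(1\le j<l)
\]
thus has $\lessapprox X^{n_0/2}$ solutions when all $b_j=0$. By orthogonality it has no more for any other choice of the $b_j$. There are $O(X^{l(l-1)/2})$ relevant choices, so the first equation alone has $\lessapprox X^{n_0-l}$ solutions. Sum over the dyadic ranges and $n=0$ by Minkowski's inequality.
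\end{proof}

\subsection{Two facts about the minor arcs}
For fixed $C$ and $t\in\mi$,
\begin{equation}\label{dioph}
\#\{|n|\le CR^2:\|nt\|\le CR^{2-k}\}\lesssim R.
\end{equation}
Indeed, Dirichlet's theorem gives a reduced fraction with $|t-a/q|\le q^{-2}$ and $R<q\le R^{k-1}$. As $n$ runs over an interval of length $q/2$, the points $nt$ are $1/(2q)$-separated modulo $1$. So the count is $\lesssim(R^2/q+1)(qR^{2-k}+1)\lesssim R$.

We also quote \cite[Lemma 3.6]{ACHK}, where the minor arcs contain ours:
\begin{equation}\label{achk}
\int_\mi\sup_\xi\Big|\frac1R\sum_{|n|\le R}e(t|n|^k+\xi n)\Big|^{d_0}dt\lessapprox R^{-k}.
\end{equation}

\section{The circle method decomposition}\label{s:circle}

Fix a smooth $w:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let
\[
K_t(n)=R^{-1}w(n/R)e(tn^k)\quad(n\in\Z),\qquad T_tf=T_{R,t}f=f*K_t^{\otimes d}.
\]
For measurable $\Omega\subset\T$ define
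\[
B_\Omega f=B_{R,\Omega}f=\max_{\lambda\in\{1,\dots,R^k\}}\Big|R^k\int_\Omega e(-\lambda t)T_tf\,dt\Big|.
\]
Take $\Omega=\T$, $f\ge0$, $\lambda=r^k$ and $2r\le R<4r$. By orthogonality the expression inside the maximum is at least $R^{k-d}\sum f(x-n)$, the sum being over the $n\in S_r$ with nonnegative coordinates. The other orthants are reflections of this one. In view of \eqref{count}, it suffices to prove both theorems for
\begin{equation}\label{split}
\sup_RB_{R,\Maj}f+\sup_RB_{R,\mi}f.
\end{equation}

\begin{prop}\label{major}
If $2\le p'\le\rho$, then $\|\sup_RB_{R,\Maj}f\|_p\lesssim\|f\|_p$.
\end{prop}

\begin{prop}\label{minor}
{\rm(i)} If $d>d_*(k)$, there is a $v$ with $2\le v<\rho$ such that $[B_{R,\mi}]_v\lesssim R^{k-d/v}$ for all $R$.

{\rm(ii)} If $d_0<d\le2s_0$ and $2\le v<\min\{\rho,v_0\}$, then $[B_{R,\mi}]_v\lesssim R^{-\delta}$.
\end{prop}

Proposition~\ref{minor} is trivial for bounded $R$, so we assume in its proof that $R$ is large.

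\section{Major arcs bounds}\label{s:major}

Let $G(a,q,b)=q^{-1}\sum_{x\bmod q}e((ax^k+bx)/q)$, and let $\gamma(q)$ be the maximum of $|G(a,q,b)|$ over all $b$ and all $a$ coprime to $q$. By the Chinese remainder theorem, $\gamma(q_1q_2)\le\gamma(q_1)\gamma(q_2)$ for coprime $q_1,q_2$. Weil's bound gives $\gamma(q)\lesssim q^{-1/2}$ for prime $q$. Hua's bound \cite[Theorem 7.1]{Vau} gives $\gamma(q)\lesssim_\epsilon q^{\epsilon-1/k}$ for all $q$, and we use it for higher prime powers. Since $k\ge3$, these imply
\begin{equation}\label{euler}
\sum_qq\,\gamma(q)^{7k/4}\le\prod_{\varpi\text{ prime}}\big(1+O(\varpi^{-5/4})\big)<\infty.
\end{equation}

For $(a,q)=1$ and $\tau\in\R$ put $Z=1+|\tau|$, $\Gamma=\gamma(q)Z^{-1/k}$ and
\[
M_{a,q,\tau}f=\sup_{R\ge q\max(1,|\tau|)}|T_{R,\,a/q+\tau R^{-k}}f|.
\]

\begin{lemma}\label{arc}
We have $\|M_{a,q,\tau}f\|_2\lesssim\Gamma^d\log(2Z)\|f\|_2$.
\end{lemma}

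\begin{proof}
Let $t=a/q+\tau R^{-k}$. Poisson summation gives
\[
m_R(\xi):=\sum_nK_t(n)e(n\xi)=\sum_{b\in\Z}G(a,q,b)\,I\big(R(\xi-b/q)\big),
\]
where $I(\zeta)=\int w(z)e(\tau z^k+\zeta z)\,dz$. Van der Corput's lemma gives $|I(\zeta)|\lesssim Z^{-1/k}$. Integration by parts gives $|I(\zeta)|\lesssim|\zeta|^{-2}$ for $|\zeta|\ge CZ$, and hence $|I(\zeta)|\lesssim Z^2|\zeta|^{-2}$ for all $\zeta$. Also $|I(\zeta)-I(0)|\lesssim|\zeta|$. The arguments of $I$ above are spaced $R/q\ge Z/2$ apart, so $|m_R|\lesssim\Gamma$.

Let $b_0/q$ be a point of $q^{-1}\Z$ nearest to $\xi$, and let $\beta=\xi-b_0/q$. Fix $\phi\in C_c^\infty(-\frac12,\frac12)$ with $\phi(0)=1$, and put $n_R(\xi)=G(a,q,b_0)I(0)\phi(R\beta)$. Then $|n_R|\lesssim\Gamma$ and
\[
|m_R-n_R|\lesssim\gamma(q)\Big(\min\big\{R|\beta|,\,Z^2(R\beta)^{-2}\big\}+Z^2q^2R^{-2}\Big).
\]
Using the smaller of this bound and $O(\Gamma)$ for each $R$, we get $\sum_R|m_R-n_R|\lesssim\Gamma\log2Z$. Therefore
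\[
\sum_R|m_R^{\otimes d}-n_R^{\otimes d}|\lesssim\Gamma^d\log2Z
\]
on $\T^d$. By a square function and Plancherel's theorem, it remains to bound the maximal operator with multipliers $n_R^{\otimes d}$.

Each $n_R^{\otimes d}$ is a product of two multipliers. The first is independent of $R$ and is $O(\Gamma^d)$. The second is $\phi(R\beta)^{\otimes d}$, whose kernel is $(q/R)^d\check\phi^{\otimes d}(n/R)\mathbf 1_{q\Z^d}(n)$. For $R\ge q$ these convolutions are dominated by the Hardy--Littlewood maximal function along $q\Z^d$, whose $\ell^2$ norm does not depend on $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{major}]
Substituting $t=a/q+\tau R^{-k}$ on each arc gives
\[
\sup_RB_{R,\Maj}f\le\sum_q\sum_{\substack{a\le q\\(a,q)=1}}\int_\R M_{a,q,\tau}f\,d\tau.
\]
The Hardy--Littlewood maximal function dominates $M_{a,q,\tau}$, which is therefore uniformly bounded on $\ell^{p_1}$ for each $p_1>1$. Interpolate this with Lemma~\ref{arc}. As $p_1\to1$, the weight carried by the $\ell^2$ bound tends to $2/p'\ge2k/d$. So for a suitable $p_1$ we get
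\[
\|M_{a,q,\tau}\|_{\ell^p\to\ell^p}\lesssim\gamma(q)^{7k/4}(1+|\tau|)^{-7/4}.
\]
Integrate in $\tau$ and apply \eqref{euler}.
\end{proof}

\section{Minor arcs bounds: one frequency}\label{s:one}

\subsection{Reduction to Weyl sums}
Put
\[
g_t(h)=\frac1R\sum_nw\Big(\frac{n+h}R\Big)w\Big(\frac nR\Big)e(t\Delta_h(n)),\qquad
\mu_v(t)=\Big(\frac1R\sum_{h\ne0}|g_t(h)|^{v/2}\Big)^{2/v}.
\]
Then $g_t$ is $O(1)$ and is supported in $|h|\le2R$. In particular $\mu_u\lesssim\mu_v\lesssim1$ for $2\le u\le v$.

Let $\beta_v(t)$ be the norm of convolution with $R^{-1}g_t(h)\mathbf 1_{h\ne0}$ on $\Z$, from $\|\cdot\|_{(v')}$ to $\|\cdot\|_{(v)}$. Young's inequality gives $\beta_v\le\mu_v$. As in \eqref{local}, $\beta_u\lesssim\beta_v$ for $2\le u\le v$.

If $T$ is convolution with $K_t$ on $\Z$, then $T^*T$ has kernel $R^{-1}g_t$. The term $h=0$ has norm $O(R^{-2/v})$ between the same spaces, so $[T]_v^2\lesssim R^{-2/v}+\beta_v(t)$. Since $v'\le2$, Minkowski's inequality lets us apply this bound one coordinate at a time. We obtain
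\begin{equation}\label{TT}
[T_t]_v\lesssim R^{-d/v}+\beta_v(t)^{d/2},\qquad
[B_\Omega]_v\lesssim R^k\int_\Omega\big(R^{-d/v}+\beta_v(t)^{d/2}\big)\,dt.
\end{equation}

\subsection{Regular sets of frequencies}
Let $C_0=C_0(k)$ be a large constant. Given $\Omega\subset\T$ and integers $D$ and $1\le l\le k-1$, define
\[
\nu_l(t,D)=1+R^k\,\big|\{t'\in\Omega:\|D(t-t')\|\le C_0R^{l-k}\}\big|.
\]
Let $E$ be the largest number of divisors of a positive integer up to $R^k$, so that $E\lessapprox1$. Let $C_1$ be large in terms of $C_0$ and $k$. We call $\Omega$ \emph{regular} if
\begin{equation}\label{reg}
\sum_{0<|D|\le C_0R^l}\nu_l(t,D)\le C_1ER^l
\end{equation}
for every $t\in\Omega$ and every $1\le l\le k-1$ with $|\Omega|\le R^{-l}$.

\begin{lemma}\label{regular}
Every measurable $\Omega\subset\T$ is the disjoint union of $O(\log R)$ regular sets and a set of measure at most $R^{-k-1}$.
\end{lemma}

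\begin{proof}
Suppose that $|\Omega|\le2R^{-l}$, and let $Y=C_0R^{l-k}$. Majorizing the indicator of $\|u\|\le Y$ by a Fej\'er kernel gives
\[
\int_\Omega(\nu_l(t,D)-1)\,dt\lesssim R^kY\sum_{|n|\le1/Y}|\widehat{\mathbf 1_\Omega}(nD)|^2.
\]
Sum over $0<|D|\le C_0R^l$. The terms with $n=0$ contribute $O(R^{2l}|\Omega|^2)=O(R^l|\Omega|)$. By Parseval's identity the others contribute $O(ER^l|\Omega|)$.

By Markov's inequality there is a set $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/2$ on which \eqref{reg} holds for all $l$ with $|\Omega|\le2R^{-l}$. Passing from $\Omega$ to $\Omega'$ can only decrease $\nu_l$, so $\Omega'$ is regular. Remove it and repeat.
\end{proof}

\subsection{Mean values of $\mu_v$}

\begin{lemma}\label{mu}
Let $2\le v\le s_0$.
\begin{enumerate}
\item[(a)] For $t\in\mi$ we have $\mu_v(t)^{s_0}\lessapprox R^{-1}$.
\item[(b)] We have $\int_\mi\mu_v^{s_0}\lessapprox R^{-k}$.
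\item[(c)] If $v\le2s_0/3$ and $\Omega\subset\mi$ is regular with $|\Omega|\le R^{-1}$, then $\int_\Omega\mu_v^{s_0}\lessapprox R^{-k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $0<|h|\le2R$. For an integer $1\le z\le R$, let $\alpha(t,z)\in\T^{k-1}$ list the nonconstant coefficients of $n\mapsto t\Delta_h(n+z)$. Then $|g_t(h)|\lesssim W_{k-1}(\alpha(t,z))$ for every $z$. The two highest coefficients are $kht$ and $\binom k2h(h+2z)t$. So if $\alpha(t,z)$ and $\alpha(t',z')$ share a box, then
\[
\|kh(t-t')\|\le R^{1-k},\qquad\|2k(k-1)h(z-z')t\|\le C_0R^{2-k}.
\]
For the second inequality we doubled the condition on the second coefficient and then used the first inequality. Let
\[
\omega(t,h)=\#\{|z|\le R:\|2k(k-1)hzt\|\le C_0R^{2-k}\}\ge1.
\]
By \eqref{dioph} and the divisor bound,
\begin{equation}\label{omega}
R^{-1}\sum_{0<|h|\le2R}\omega(t,h)\lessapprox1\qquad(t\in\mi).
\end{equation}

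Apply Lemma~\ref{box} three times, using counting measure in $z$ and $R^k\,dt$ in $t$. First fix $t$ and take $M=\omega$. Next let $t$ range over $\mi$ and take $M=2R\omega$. Lastly let $t$ range over $\Omega$ and take $M=\nu_1(t,kh)\omega$. The results are
\[
\frac{|g_t(h)|^{s_0}}{\omega}\lessapprox R^{-1},\qquad
\int_\mi\frac{|g_t(h)|^{s_0}}{\omega}\,dt\lessapprox R^{-k},\qquad
\int_\Omega\frac{|g_t(h)|^{s_0}}{\nu_1(t,kh)\,\omega}\,dt\lessapprox R^{-k-1}.
\]
For any positive weight $U(h)$, H\"older's inequality gives
\[
\mu_v(t)^{s_0}\le\Big(\frac1R\sum_h\frac{|g_t(h)|^{s_0}}{U(h)}\Big)\Big(\frac1R\sum_hU(h)^{v/(2s_0-v)}\Big)^{(2s_0-v)/v},
\]
with sums over $0<|h|\le2R$. For (a) and (b) take $U=\omega$. Since $v/(2s_0-v)\le1$, the last factor is $\lessapprox1$ by \eqref{omega}. For (c) take $U=\nu_1(t,kh)\omega$. Now $v/(2s_0-v)\le1/2$, and the last factor is $\lessapprox1$ by Cauchy--Schwarz, \eqref{omega} and \eqref{reg}.
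\end{proof}

\subsection{Proof of Proposition~\ref{minor}, first part}
We prove (ii), and (i) for $d>2k^3/(k+2)$. The key estimate is
\begin{equation}\label{goal}
R^k\int_\mi\beta_v(t)^{d/2}dt\lesssim R^{-\delta}.
\end{equation}
If \eqref{goal} holds with $v=\rho$, then it holds for $2\le v\le\rho$, and (i) follows from \eqref{TT} by taking $v$ slightly below $\rho$.

Suppose first that $d>2s_0$, and let $u=\min\{\rho,s_0\}$. As $g_t$ is bounded, $\beta_\rho^{d/2}\le\mu_\rho^{k\rho/2}\lesssim\mu_u^{ku/2}$. Since $ku/2>s_0$, parts (a) and (b) of Lemma~\ref{mu} give \eqref{goal} with $v=\rho$.

Suppose next that $d_0<d\le2s_0$. Let $\sigma(t)=\sup_\xi|\sum_nK_t(n)e(n\xi)|$. Completion and partial summation, applied separately to $n\ge0$ and $n<0$, turn \eqref{achk} into $\int_\mi\sigma^{d_0}\lessapprox R^{-k}$. The Fourier transform of $R^{-1}g_t$ takes values in $[0,\sigma(t)^2]$ and has mean $R^{-1}g_t(0)$. Hence $\beta_2\le\sigma^2$. Also $\sigma^2\lesssim R^{-1}+\mu_2$. By Lemma~\ref{mu}, the function $\Psi=\mu_{s_0}^{s_0}+\sigma^{d_0}$ therefore satisfies
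\[
\sup_\mi\Psi\lesssim R^{-\delta},\qquad\int_\mi\Psi\lessapprox R^{-k}.
\]
If $1/v=(1-\vartheta)/s_0+\vartheta/2$ with $0\le\vartheta\le1$, the Riesz--Thorin theorem gives
\[
\beta_v^{d/2}\le\mu_{s_0}^{d(1-\vartheta)/2}\sigma^{d\vartheta}\le\Psi^{d(1-\vartheta)/(2s_0)+d\vartheta/d_0}.
\]
The last exponent exceeds $1$ exactly when $v<v_0$. So \eqref{goal} holds for $2\le v<v_0$, and (ii) follows from \eqref{TT}.

Finally, $(d-d_0)/(2s_0-d_0)\ge(d-k^2)/(2s_0-k^2)$ because $d_0\le k^2$ and $d\le2s_0$. Hence
\[
\frac d{v_0}\le\frac d2-\frac{k+1}k(d-k^2).
\]
The right side is less than $k$ when $d>2k^3/(k+2)$. In that case $\rho<v_0$, and (i) follows. \qed

\section{Minor arcs bounds: many frequencies}\label{s:many}

It remains to prove Proposition~\ref{minor}(i) when $k^2+10^4k<d\le2s_0$. We assume this throughout the section. Write $d=s+ck$, so that
\[
k>10^4,\qquad c>9999,\qquad\rho=k+1+c.
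\]
Implied constants below are uniform in the real parameters $j$, $\eta$ and $u$, which stay in bounded ranges.

\subsection{A mean value estimate}
Let $L\ge2$ be even. For $\bt\in\T^L$ and $\bx\in\Z^L\cap[-2R,2R]^L$, let $\alpha(\bt,\bx)\in\T^k$ list the nonconstant coefficients of
\[
n\mapsto\sum_{i=1}^L(-1)^it_i(n-x_i)^k.
\]
Define
\[
\Phi_u(\bt)=\Big(R^{-L}\sum_\bx W_k(\alpha(\bt,\bx))^u\Big)^{1/u}.
\]

\begin{lemma}\label{multi}
Let $\Omega$ be regular with $|\Omega|=R^{j-k}$, where $j\ge0$ and $L\le k-j$. If $1\le u\le s/(j+L+1)$, then
\[
R^{kL}\int_{\Omega^L}\Phi_u(\bt)^s\,d\bt\lessapprox1.
\]
\end{lemma}

\begin{proof}
We may take $u=s/(j+L+1)$. Fix $\bx$, and suppose that its entries take $l+1$ distinct values. These values partition $\{1,\dots,L\}$ into $l+1$ blocks. For each $i$ let
\[
P_i(X)=\prod_y(X-y),\qquad D_i=k!\,P_i(x_i),
\]
where $y$ runs over the $l$ values other than $x_i$. Then $0<|D_i|\le C_0R^l$.

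Suppose that $\alpha(\bt,\bx)$ and $\alpha(\bt',\bx)$ share a box, and put $z_i=(-1)^i(t_i-t_i')$. Then $\|k!\sum_iz_ix_i^n\|\lesssim R^{n-k}$ for $0\le n<k$. The coefficient of $X^n$ in $P_i$ is an integer of size $O(R^{l-n})$, and $P_i$ vanishes at the entries outside the block of $i$. Forming the corresponding linear combination gives
\begin{equation}\label{block}
\Big\|D_i\sum_{i':\,x_{i'}=x_i}z_{i'}\Big\|\le C_0R^{l-k}.
\end{equation}

Give each variable $t_i'\in\Omega$ the measure $R^k\,dt_i'$. The conditions \eqref{block} for different blocks involve different variables. For a singleton block $\{i\}$ we have $l\ge1$, and the solutions have measure at most $\nu_l(t_i,D_i)$. For a block of size $n\ge2$, fix all but one of its variables. This shows that the solutions have measure $\lesssim R^{j(n-1)+l}\le R^{(j+L)(n-1)}$. So Lemma~\ref{box} applies on $\Omega^L$ with
\[
M(\bt,\bx)=CR^{(j+L)(L-1-l)}\prod_{\{i\}\text{ a block}}\nu_l(t_i,D_i).
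\]
It gives, for each $\bx$,
\begin{equation}\label{weighted}
R^{kL}\int_{\Omega^L}\frac{W_k(\alpha(\bt,\bx))^s}{M(\bt,\bx)}\,d\bt\lessapprox1.
\end{equation}

The product has at most $L$ factors, each at least $1$. Hence
\[
M(\bt,\bx)^{1/(j+L)}\lesssim R^{L-1-l}\Big(1+\sum_{\{i\}\text{ a block}}\nu_l(t_i,D_i)\Big).
\]
A given partition into $l+1$ blocks arises from $O(R^{l+1})$ vectors $\bx$. By the divisor bound, $\lessapprox R$ of these give any prescribed value of $D_i$. Since $|\Omega|\le R^{-l}$, we may use \eqref{reg} to conclude that
\[
R^{-L}\sum_\bx M(\bt,\bx)^{1/(j+L)}\lessapprox1\qquad(\bt\in\Omega^L).
\]
As $u/(s-u)=1/(j+L)$, H\"older's inequality in $\bx$ now gives
\[
\Phi_u(\bt)^s\lessapprox R^{-L}\sum_\bx\frac{W_k(\alpha(\bt,\bx))^s}{M(\bt,\bx)}.
\]
Integrate and apply \eqref{weighted}.
\end{proof}

\subsection{Two bounds for $B_\Omega$}
We apply Lemma~\ref{multi} once to $B_\Omega$ and once to its transpose.

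\begin{lemma}\label{two}
Let $\Omega$, $j$ and $L$ be as in Lemma~\ref{multi}.
\begin{enumerate}
\item[(a)] If $[T_t]_L\lesssim R^{-\eta}$ for all $t\in\Omega$, then $[B_\Omega]_L\lessapprox R^{-\eta(d-s)/d}$.
\item[(b)] If $u=d/(j+L+1)$, then $[B_\Omega]_u\lessapprox R^{k/L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_L$ be supported in $[-2R,2R]^d$, and put
\[
\Lambda(\bt)=R^{-d}\sum_x\prod_{i\text{ even}}T_{t_i}f_i(x)\prod_{i\text{ odd}}\overline{T_{t_i}f_i(x)}.
\]
Expand the convolutions and sum over $x$ first. The normalized sum over $x$ is a product of $d$ weighted Weyl sums. Each is $O(W_k(\alpha(\bt,\bx)))$, where $\bx$ consists of the corresponding coordinates of the arguments of $f_1,\dots,f_L$. H\"older's inequality in these arguments gives
\begin{equation}\label{Lambda}
|\Lambda(\bt)|\lesssim\Phi_u(\bt)^d\prod_i\|f_i\|_{(u')}.
\end{equation}
In both parts it suffices to test $B_\Omega$ on functions supported in $[0,R)^d$.

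(a) The transpose of $T_t$ is $T_t$ conjugated by $x\mapsto-x$. Linearize the maximum and dualize. It then suffices to bound
\[
\Big\|R^k\int_\Omega T_t\psi_t\,dt\Big\|_{(L)},\qquad\psi_t(x)=\psi(x)e(-t\lambda(x)),
\]
where $\lambda(x)$ is an arbitrary integer-valued function, $\psi$ is supported in $[-2R,2R]^d$, and $\|\psi\|_{(2)}=1$. The $L$th power of this norm is $R^{kL}\int_{\Omega^L}\Lambda(\bt)\,d\bt$ with $f_i=\psi_{t_i}$. By \eqref{Lambda}, $|\Lambda|\lesssim\Phi_2^d$. By duality $\|T_t\psi_t\|_{(L)}\le[T_t]_L$, so H\"older's inequality also gives $|\Lambda|\lesssim R^{-\eta L}$. A geometric mean of the two bounds is
\[
|\Lambda(\bt)|\lesssim\Phi_2(\bt)^sR^{-\eta L(d-s)/d}.
\]
Lemma~\ref{multi} applies, since $s/(j+L+1)\ge k\ge2$.

(b) Let $u_0=s/(j+L+1)\le u$. Since $W_k\lesssim1$, we have $\Phi_u^u\lesssim\Phi_{u_0}^{u_0}$, and so $\Phi_u^d\lesssim\Phi_{u_0}^s$. For each fixed $\lambda$, \eqref{Lambda} and Lemma~\ref{multi} give
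\[
\Big\|R^k\int_\Omega e(-\lambda t)T_tf\,dt\Big\|_{(L)}^L\lesssim R^{kL}\|f\|_{(u')}^L\int_{\Omega^L}\Phi_{u_0}^s\lessapprox\|f\|_{(u')}^L.
\]
Sum over the $R^k$ values of $\lambda$. Finally, $\|B_\Omega f\|_{(2)}\lesssim\|B_\Omega f\|_{(L)}$ because $B_\Omega f$ is supported in a cube of side $O(R)$.
\end{proof}

\subsection{Proof of Proposition~\ref{minor}, second part}

\emph{Step 1: removing the typical frequencies.}
Choose an integer $l$ with $k/4\le l<k/4+2$ and $k-l$ odd. Let $V=2l(l+1)$. Then $d/16\le V\le2s_0/3$ and $V\ge\rho$. Put
\[
\Omega_0=\{t\in\mi:\mu_V(t)^{d/2}\le R^{-k-1}\}.
\]
By \eqref{TT}, $[B_{\Omega_0}]_v\lesssim R^{k-d/v}$ whenever $k\le d/v\le k+1$. It therefore suffices to prove
\begin{equation}\label{rest}
[B_{\mi\setminus\Omega_0}]_\rho\lesssim R^{-\delta},
\end{equation}
since we may then use \eqref{local} and take $v$ slightly below $\rho$.

Lemma~\ref{hua} gives $\int_\T\mu_V^{l(l+1)}\lessapprox R^{-l}$. Hence
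\[
|\mi\setminus\Omega_0|\lessapprox R^{-l+2(k+1)l(l+1)/d}.
\]
Since $4(k+1)(l+1)<(k+1)(k+12)<d$, the exponent is less than $-l/2$. So $|\mi\setminus\Omega_0|\le R^{-k/8}$ for large $R$.

\emph{Step 2: passing to regular sets.}
Split $\mi\setminus\Omega_0$ into $O(\log R)$ sets according to the dyadic size of $\mu_V^{d/2}$, and apply Lemma~\ref{regular} to each. By \eqref{TT}, a set of measure at most $R^{-k-1}$ contributes $O(R^{-1})$ to \eqref{rest}. So it suffices to prove $[B_\Omega]_\rho\lesssim R^{-\delta}$, uniformly for regular sets $\Omega\subset\mi$ with
\[
|\Omega|=R^{j-k},\quad j\le7k/8,\qquad\mu_V^{d/2}\eqsim R^{-\eta}\text{ on }\Omega,\quad\eta\le k+1.
\]
For such a set, \eqref{TT} gives
\begin{equation}\label{basic}
[T_t]_v\lesssim R^{-d/v}+R^{-\eta}\quad(t\in\Omega),\qquad
[B_\Omega]_v\lesssim R^{j-d/v}+R^{j-\eta}
\end{equation}
for $2\le v\le V$. If $j\le\eta-1/4$ we are done, so assume that $j>\eta-1/4$.

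Because $s_0<k^2$, Lemma~\ref{mu}(a) gives $\eta\ge1/2$ for large $R$. Thus $j>0$. Lemma~\ref{mu}(c) gives $R^{j+1}\lessapprox R^{2\eta s_0/d}$, so for large $R$,
\begin{equation}\label{eta}
\eta\ge\frac{d(j+1)}{2k^2}\ge\frac{j+1}2.
\end{equation}
Write $m=k-j$. Then $m\ge k/8\ge1250$.

\emph{Step 3: a gain at an exponent below $\rho$.}
Let $L$ be the largest even integer not exceeding $m$. Then $d/L>\rho>\eta$, so \eqref{basic} gives $[T_t]_L\lesssim R^{-\eta}$ on $\Omega$. By Lemma~\ref{two}(a) and \eqref{eta},
\[
[B_\Omega]_L\lessapprox R^{-a},\qquad a=\frac{c(j+1)}{2k}.
\]
Put $x_1=d/L-k$ and $\theta_1=a/x_1$. We have
\[
1\le x_1=\frac{k(\rho-L)}L\le\frac{k(c+j+3)}{m-2},
\]
and therefore
\begin{equation}\label{theta1}
\theta_1\ge\frac{(m-2)\,\Xi}{2k^2},\qquad\Xi:=\frac{c(j+1)}{c+j+3}.
\end{equation}
Note that $\Xi$ increases with $c$ and with $j$. In particular $\theta_1\gtrsim1$.

\emph{Step 4: a small loss at an exponent above $\rho$.}
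We shall find $u$ and $b\ge0$ such that
\begin{equation}\label{theta2}
[B_\Omega]_u\lessapprox R^b,\qquad x_2:=k-d/u\ge1,\qquad\theta_2:=b/x_2\le0.97\,\theta_1.
\end{equation}

Suppose that $j\le20$. Then $\eta<21$. Take $u=d/21\le V$. By \eqref{basic} and \eqref{eta} we may take $b=j/2$. Then \eqref{theta1} gives
\[
\frac{\theta_2}{\theta_1}\le\frac{20}{21}\cdot\frac{c+23}c\cdot\frac{k^2}{(k-21)(k-22)}<0.97.
\]

Suppose that $20<j\le7k/8$. Choose an even $L_1$ within distance $1$ of $(m-1)/2$, and apply Lemma~\ref{two}(b) with $L_1$. This gives $b=k/L_1$ and $x_2=m-1-L_1$. Since $m\ge1250$,
\[
\theta_2\le\frac k{(m-1)^2/4-1}\le\frac{4.01\,k}{m^2},\qquad\theta_1\ge\frac{0.499\,m\,\Xi}{k^2}.
\]
So it is enough to check that $\Xi\,(m/k)^3\ge8.3$. This follows from the table.
\[
\begin{array}{c|c|c}
\text{range of }j&\Xi\ge&m/k\ge\\\hline
20<j\le k/5&20&4/5\\
k/5<j\le3k/4&1600&1/4\\
3k/4<j\le7k/8&4280&1/8
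\end{array}
\]

\emph{Step 5: interpolation.}
We have $d/L=k+x_1$, $d/u=k-x_2$ and $d/\rho=k$. Apply the Riesz--Thorin theorem to the linearizations of $B_\Omega$, using Step 3 and \eqref{theta2}. This gives $[B_\Omega]_\rho\lessapprox R^\kappa$, where
\[
\kappa=\frac{bx_1-ax_2}{x_1+x_2}=\frac{x_1x_2}{x_1+x_2}(\theta_2-\theta_1)\le-0.015\,\theta_1.
\]
As $\theta_1\gtrsim1$, this proves \eqref{rest} and completes the proof of Proposition~\ref{minor}. \qed

\section{Proof of Theorems~\ref{main} and~\ref{second}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Here $p'=\rho$, so Proposition~\ref{major} bounds the first term of \eqref{split}. By homogeneity it remains to show that
\[
\#\{\sup_RB_{R,\mi}f>1\}\lesssim\|f\|_p^p.
\]
Let $v$ be given by Proposition~\ref{minor}(i). Then $v'>p$, and \eqref{local} gives
\[
\|B_{R,\mi}f\|_{v'}^{v'}\lesssim R^{(k-d/v)v'}\|f\|_{v'}^{v'}=R^{(d-k)(p-v')}\|f\|_{v'}^{v'}.
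\]
Let $F$ be the union of the cubes $\{x:|x-y|_\infty\le|f(y)|^{1/(d-k)}\}$ over all $y$ with $|f(y)|>1$. Then $\#F\lesssim\|f\|_p^p$.

Put $f_R=f\mathbf 1_{\{|f|\le R^{d-k}\}}$. If $x\notin F$, then $f(y)=f_R(y)$ whenever $|x-y|_\infty\le R$, so $B_{R,\mi}f(x)=B_{R,\mi}f_R(x)$. By Chebyshev's inequality,
\begin{align*}
\#\{x\notin F:\sup_RB_{R,\mi}f(x)>1\}&\le\sum_R\|B_{R,\mi}f_R\|_{v'}^{v'}\\
&\lesssim\sum_{y:\,f(y)\ne0}|f(y)|^{v'}\sum_{R:\,R^{d-k}\ge|f(y)|}R^{(d-k)(p-v')}.
\end{align*}
The inner sum is geometric and is $O(|f(y)|^{p-v'})$. This proves the weak-type bound. Marcinkiewicz interpolation with the trivial $\ell^\infty$ bound gives boundedness above the endpoint, and the unit mass rules out the other exponents.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
By interpolation with $\ell^\infty$ we may assume that $p\le2$. Proposition~\ref{major} bounds the first term of \eqref{split}. By Proposition~\ref{minor}(ii) and \eqref{local}, $\|B_{R,\mi}\|_{\ell^p\to\ell^p}\lesssim R^{-\delta}$. Summing over $R$ bounds the second term.
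\end{proof}

\section{Ergodic arithmetic $k$-spherical averages}\label{s:erg}

Let $U=(U_1,\dots,U_d)$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$, and put
\[
\mathfrak A_rf(x)=\frac1{N(r)}\sum_{n\in S_r}f(U^nx).
\]
The family is called strongly ergodic if $(U_1^q,\dots,U_d^q)$ is ergodic for every $q\ge1$.

\begin{cor}
Let $k\ge3$ and $p=d/(d-k)$. If $d>d_*(k)$, then $f\mapsto\sup_r|\mathfrak A_rf|$ is of weak type $(p,p)$. If moreover $d>2k^2(k-1)$ and $U$ is strongly ergodic, then $\mathfrak A_rf\to\int f\,d\mu$ almost everywhere as $r\to\infty$, for every $f\in L^p(X)$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{main} by Calder\'on's transference principle. Under the further hypotheses, the convergence holds for bounded $f$ by \cite[Theorem 2]{Hug}. Bounded functions are dense in $L^p(X)$, and the maximal inequality extends the convergence to their closure.
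\end{proof}

\end{document}
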